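\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{de}{Definition}[section]
\newtheorem{pr}[de]{Proposition}
\newtheorem{thm}[de]{Theorem}
\newtheorem{lem}[de]{Lemma}
\newtheorem{nt}[de]{Notation}
\newtheorem{cor}[de]{Corollary}
\newtheorem{rmk}[de]{Remark}
\def\E{{\rm E}}
\def\T{{\rm T}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Um{{\rm Um}}
\def\Gen{{\rm Gen}}
\def\Spec{{\rm Spec}\,}
\def\kb{\bar{k}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\eop}{\hfill{$\square$}\medskip}

\begin{document}
\title{Equality of Linear and Tame Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\it Mathematics Subject Classification:
13C10, 13E15, 14R10, 19A13, 19B14}
\end{center}

\begin{center}{\it Key words: unimodular rows, elementary orbits, tame
automorphisms, generators of algebras, embeddings}
\end{center}

{\small Abstract: We prove an algebraic form of Haefliger's embedding
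theorem for finite morphisms. Let $A$ be a finite algebra over an affine
algebra $R$. In the metastable range, the orbits of the tame
automorphism group on generating $n$-tuples of $A$ correspond bijectively
to the orbits of the elementary linear group on generating rows of the
module of antisymmetric tensors in $A\otimes_RA$. As an application, a
Galois algebra of odd degree over an affine algebra of dimension $d\ge2$
has $\lceil (d+3)/2\rceil$ generators. This is about half of the Forster
bound, and it is optimal for odd $d$.}

\section{\large Introduction}

There are two kinds of elementary operations on a row. If the row
generates a module, one may add to an entry a linear combination of the
other entries. If it generates an algebra, one may add a polynomial in
the other entries. The orbits of the first kind are the subject of
unstable $K$-theory. Those of the second kind are embeddings in affine
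space up to tame automorphisms. This paper compares the two.

Chattopadhyay and Rao showed in \cite{cr} that, when $2$ is invertible,
elementary symplectic orbits of unimodular elements agree with elementary
linear orbits (see also \cite{gu}). Linear results can then be applied to
symplectic problems. We obtain a comparison of the same type for the
non-linear group, in a range of dimensions.

Let $R$ be an affine algebra over an infinite field of characteristic
$\ne2$, and let $A$ be a finite commutative $R$-algebra. No regularity or
flatness is assumed. Write $A\otimes_RA=S\oplus M$, with $S$ the ring of
symmetric tensors and $M$ the $S$-module of antisymmetric tensors. Put
$\delta f=f\otimes1-1\otimes f$. If $f_1,\ldots,f_n$ generate the algebra
$A$, then $\delta f_1,\ldots,\delta f_n$ generate the module $M$. So we
have a map from tame orbits to linear orbits,
$$\delta:\Gen_n(A)/\T_n(R)\longrightarrow\Gen_n(M)/\E_n(S).$$
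Let $h$ be the dimension of the variety of triple points of
$\Spec A\to\Spec R$ (Definition \ref{triangle}). If $A$ is \'etale over
$R$, then $h\le\dim R$. For $n\ge3$ our main result, Theorem \ref{main},
says that
\begin{itemize}
\item the map $\delta$ is surjective if $2n\ge h+3$. In this range the
algebra $A$ has $n$ generators if and only if the module $M$ does;
\item the map $\delta$ is bijective if $2n\ge h+8$.
\end{itemize}

Earlier general results concern the stable range, which is about twice as
high. Kaliman \cite{ka}, and Nori and Srinivas \cite{sr}, showed that a
smooth affine variety of dimension $d$ embeds in $\mathbb{A}^{2d+1}$,
and that its embeddings in $\mathbb{A}^N$, $N\ge2d+2$, are all
equivalent. Obstructions to embeddings in smaller spaces appear in
\cite{bms}. First and Reichstein \cite{fr} extended Forster's bound to
algebras. It gives $d+1$ generators for a finite \'etale algebra over an
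affine algebra of dimension $d$, and Shukla and Williams \cite{sw} showed
that this cannot be improved in general.

In \S7 we go below these bounds. We characterise the smooth affine
$d$-folds that embed in $\mathbb{A}^N$, for $2N\ge3d+3$, by the number of
generators of a module. We halve the Forster bound for Galois algebras of
odd degree, and classify their generating tuples by unimodular rows. Over
an algebraically closed field we lower the bound for all \'etale algebras
over a smooth base of dimension at least $3$.

The model for the theorem is Haefliger's classification of smooth
embeddings by antisymmetric maps \cite{ha}. Correcting one coordinate at a
time is the method of removal of singularities of Gromov and Eliashberg
\cite{ge}. Working over a fixed map to $\mathbb{A}^d$ is a device from
their embedding theorem for Stein manifolds \cite{eg}. What has to be
supplied here is an exact substitute for approximation (\S3), and a general
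position theorem for chains of elementary operations (\S4, \S5).

The result has two limitations. The bound $h+3$ is sharp
(Remark \ref{sharp}), but we do not know the best constant for
injectivity. Also, the finite map is kept fixed. We do not classify
embeddings of a variety under all automorphisms of the ambient space.

\section{\large Preliminaries}

Throughout, $k$ is an infinite field of characteristic $\ne2$ with
algebraic closure $\kb$. The ring $R$ is a finitely generated
$k$-algebra, $A$ is a commutative $R$-algebra which is finite as a
module, and $n\ge3$.

\begin{nt}{\rm Let $B=A\otimes_RA$, and let $\tau$ be the exchange of the
factors. Its eigenspaces for $1$ and $-1$ are $S$ and $M$. Let
$I=\ker(B\to A)$, so that $I=MB$. For an $S$-submodule $N$ of $M$ we have
$NB=N\oplus NM$, and hence $NB\cap M=N$.

We write $\Gen_n(A)$ for the set of $n$-tuples that generate $A$ as an
$R$-algebra, and $\Gen_n(M)$ for the set of rows of length $n$ that
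generate $M$ over $S$. An element of $M$ is {\it exact} if it lies in
$\delta A$.}
\end{nt}

\begin{de}{\rm {\bf The Group $\T_n(R)$:} This is the group of
$R$-automorphisms of $R[X_1,\ldots,X_n]$ generated by those which add to
one variable a polynomial in the others. It contains $\SL_n(k)$, and acts
on $\Gen_n(A)$ by substitution. Its orbits are the {\it tame orbits}.}
\end{de}

\begin{de}{\rm Let $\omega\in\Gen_n(M)$. A {\bf move at $i$} adds to
$\omega_i$ an $S$-linear combination of the other entries. A
{\bf transvection} is an operation
$$\omega\mapsto\omega+v\,s\,\lambda(\omega),$$
where $v\in k^n$, $s\in S$, and $\lambda$ is a linear form on $k^n$ with
$\lambda(v)=0$. Either kind of operation generates the action of
$\E_n(S)$.}
\end{de}

\begin{lem}\label{basic}
A tuple $f$ lies in $\Gen_n(A)$ if and only if $\delta f\in\Gen_n(M)$.
The map $\delta$ takes each tame orbit into an $\E_n(S)$-orbit.
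\end{lem}

Proof: Put $a^+=a\otimes1+1\otimes a\in S$. Then
$$2\delta(ab)=b^+\delta a+a^+\delta b,\qquad
2(a\otimes b-b\otimes a)=b^+\delta a-a^+\delta b.$$
So $\delta A$ generates $M$, and $\delta$ of a polynomial in some of the
$f_l$ is an $S$-combination of the corresponding $\delta f_l$. This gives
the last assertion and the ``only if'' part. Suppose $\delta f$ generates
$M$, and let $C=R[f]$. Then $A\otimes_CA=A$. Thus $(A/C)\otimes_CA=0$,
and $A=C$ by Nakayama's lemma. \eop

\begin{de}\label{triangle}{\rm A {\bf triangle} is a closed subscheme $W$
of length $3$ in the fibre of $\Spec A$ over a $\kb$-point of $\Spec R$. A
{\bf side} of $W$ is a closed subscheme $D\subset W$ of length $2$. A
{\bf corner} is a pair $(x,W)$ with $x$ a point of $W$.

Triangles are the $\kb$-points of a relative Hilbert scheme. Likewise the
pairs $(W,D)$ form a variety $\Theta$, possibly reducible. We set
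$h=\dim\Theta$. The empty set has dimension $-\infty$.}
\end{de}

A triangle is {\it planar} if $\mathcal{O}_W\cong\kb[a,b]/(a,b)^2$. Its
sides then form a projective line. Otherwise $\mathcal{O}_W$ is generated
by one element, and $W$ has finitely many sides. The variety of corners
has dimension at most $h$.

An element $m\in M$ {\it kills} a side $D$ if its image in
$\mathcal{O}_D\otimes\mathcal{O}_D$ is zero. At a corner $(x,W)$, let
$L\subset\mathcal{O}_W$ be the ideal of $x$; it has dimension $2$.
Evaluating the first factor at $x$ gives a {\it value} $m(x,\cdot)\in L$.
We say that $m$ {\it kills} the corner if this value is zero. The
following facts are immediate.
\begin{itemize}
\item If $x\in D$, then $m$ kills $D$ if and only if $m(x,\cdot)$
vanishes in $\mathcal{O}_D$. This is one linear condition.
\item $\delta f$ kills $D$ if and only if $f$ is constant on $D$. It
kills a corner of $W$ if and only if $f$ is constant on $W$.
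\item The map $S\otimes_k\kb\to\mathcal{O}_W$, $s\mapsto s(x,\cdot)$, is
onto. The values of a row in $\Gen_n(M)$ generate the ideal $L$.
\end{itemize}

{\it General} means outside a proper closed subset of an affine space
over $k$. As $k$ is infinite, general $k$-points exist. A general element
of $S$ is taken in the $k$-span of a fixed finite set of $R$-module
generators of $S$. We use the following dimension count repeatedly. Let
$V$ be an affine space and $Z\subset Y\times V$ a constructible set. If
the fibres of $Z$ over $Y$ have codimension at least $a$ in $V$, then its
fibre over a general point of $V$ has dimension at most $\dim Y-a$.

\section{\large Subalgebras without Triple Points}

\begin{de}{\rm A submodule $N\subset M$ is {\bf good} if no corner is
killed by all elements of $N$. We put $A_N=\{g\in A:\delta g\in N\}$.
This is an $R$-subalgebra of $A$.}
\end{de}

The next lemma converts linear operations into polynomial ones.

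\begin{lem}\label{good}
If $N$ is good, then $M=\delta A+N$, and $N$ is generated by
$\delta A_N$.
\end{lem}

Proof: Both assertions can be checked after faithfully flat base change.
So we may assume that $k=\kb$, and replace $R$ by its completion at a
maximal ideal. Then $A=\prod A_x$ is a product of local rings, and
$K=I/NB$ is the direct sum of modules $K_{x,y}$ over $A_x\otimes_RA_y$.
The antisymmetric part of $K$ is $M/N$.

Regard $K$ as an $A$-module through the first factor. Its fibre at $x$ is
$\gm_x/J_x$, where $\gm_x\subset A/\gm_RA$ is the ideal of $x$, and $J_x$
is generated by the $m(x,\cdot)$, $m\in N$. Since $N$ is good, $J_x$ has
colength at most $2$. So the fibre has dimension at most $1$, and
$K_{x,y}\ne0$ for at most one $y$. This relation between $x$ and $y$ is
symmetric. It divides the points into singletons and pairs, and the
idempotent of each part lies in $A_N$. We may treat the parts separately.
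If $K=0$ there is nothing to prove.

{\it Case $(1)$:} $A=A_x\times A_y$ and $K_{x,y}\ne0$. Here $K_{x,y}$ is
a quotient ring of $A_x\otimes_RA_y$. By Nakayama's lemma both $A_x$ and
$A_y$ map onto it. We have $M/N\cong K_{x,y}$, and $\delta$ becomes
$(a,b)\mapsto a-b$, which is onto. The ring $A_N$ is the fibre product of
$A_x$ and $A_y$ over $K_{x,y}$. It maps onto both factors, and
$A_x\otimes_{A_N}A_y=K_{x,y}$. Hence $\delta A_N$ generates the ideal
$NB$, and so it generates $N$.

{\it Case $(2)$:} $A$ is local and $K\ne0$. Write $A$ as a quotient of
$P=R[[X_0,\ldots,X_\nu]]$. Let $M_P$ be the module of antisymmetric
elements of $R[[X,X']]$, and let $\tilde N\subset M_P$ be the preimage of
$N$. It is enough to prove the two assertions for $\tilde N$.

As $\tilde N$ contains $\delta(\ker(P\to A))$, the series $m(0,X')$,
$m\in\tilde N$, generate an ideal of colength $2$ in $k[[X']]$. After a
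linear change of variables this ideal is $(X_0'^2,X'_1,\ldots,X'_\nu)$.
Choose $\nu+1$ elements of $\tilde N$ whose values generate it, and let
$N_0\subset M_P$ be the submodule which they generate. These values form a
regular sequence. Therefore $Q=R[[X,X']]/(N_0)$ is free of rank $2$ over
$P=R[[X]]$, and $K_0=\ker(Q\to P)$ is free of rank $1$.

For $g\in P$, the element $1\otimes g$ acts on $K_0$ as
$\sigma(g)\otimes1$, for a unique $\sigma(g)\in P$. Thus $\sigma$ is an
$R$-algebra endomorphism of $P$, and applying $\tau$ shows that
$\sigma^2=1$. The action of $K_0$ on itself gives a $P$-linear map
$\partial:K_0\to P$ with
$$\partial(\delta g)=g-\sigma g,\qquad\partial\tau=\sigma\partial.$$

We claim that $\sigma\ne1$. Otherwise $K_0^2=0$, and so
$(X_0-X_0')^2\in N_0M_P$. Reduce modulo $\gm_R$ and all the variables
other than $X_0,X'_0$. The elements of $N_0$ then have order at least
$2$, since they are antisymmetric and their values lie in $(X_0'^2)$. The
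elements of $M_P$ have order at least $1$. This is a contradiction.

As $2$ is invertible, we may choose new variables for $P$ which are
eigenvectors of $\sigma$. Those with eigenvalue $-1$ generate the
principal ideal $\partial K_0$. So there is exactly one of them, say $T$.
Hence $\partial$ is injective, and it identifies $M_P/N_0$ with
$TP^\sigma$. If $m\in M_P$ corresponds to $\eta\in TP^\sigma$, then
$m\equiv\delta(\eta/2)$ modulo $N_0$. This proves the first assertion. It
also shows that $\tilde N$ is generated by $N_0$ and exact elements.

Finally, $\delta P^\sigma\subset N_0$, so there is a surjection
$P\otimes_{P^\sigma}P\to Q$. Both sides are free of rank $2$ over $P$, so
it is an isomorphism. Thus $\delta P^\sigma$ generates $N_0$. \eop

\begin{lem}\label{poly}
If $N=\sum_lS\,\delta f_l$ is good, then $A_N$ is the $R$-subalgebra $C$
generated by the $f_l$.
\end{lem}

Proof: We have $C\subset A_N$ and $B/NB=A\otimes_CA$. Since $N$ is good,
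the closed fibres of $\Spec A\to\Spec C$ have length at most $2$. After
localising at a maximal ideal of $C$, we can write $A=C+Ct$. Then
$A/C\cong C/\mathfrak{c}$, where the conductor $\mathfrak{c}$ is an ideal
of $A$. Let $g=a+bt\in A_N$, with $a,b\in C$. The image of $\delta g$ in
$(A/C)\otimes_CA\cong A/\mathfrak{c}$ is $b$. So $b\in\mathfrak{c}$, and
$g\in C$. \eop

\section{\large Removal of Collinear Triples}

In this section and the next, all rows belong to $\Gen_n(M)$.

\begin{nt}{\rm For a row $\omega$ and a corner $(x,W)$, let
$\Pi\subset\kb^n$ consist of the vectors $(\ell(\omega_i(x,\cdot)))_i$,
where $\ell$ runs over the linear forms on $L$. It has dimension $1$ or
$2$, and $\lambda(\omega)$ kills the corner if and only if
$\lambda(\Pi)=0$. The corner is {\it flat} if $\dim\Pi=1$. In that case
$L$ is principal, so $W$ is not planar.

For a subspace $\Lambda\subset k^n$, let $C_\Lambda(\omega)$ be the closed
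set of corners at which $\Pi$ has dimension at most $1$ modulo $\Lambda$.
We write $C_v$ when $\Lambda=kv$. The set of flat corners is
$C(\omega)=C_0(\omega)$, and $\kappa(\omega)$ denotes its dimension. For
$m\in M$, let $Z(m)$ be the set of corners killed by $m$.}
\end{nt}

\begin{lem}\label{direction}
Suppose $\dim C_\Lambda(\omega)\le t$ and $\dim\Lambda=a$. For general
$v\in k^n$,
$$\dim C_{\Lambda+kv}(\omega)\le\max(t,\;h-n+a+2).$$
For $v$ general in a given hyperplane, this holds with $a+3$ in place of
$a+2$.
\end{lem}

Proof: A corner outside $C_\Lambda(\omega)$ lies in
$C_{\Lambda+kv}(\omega)$ only if $v$ lies in the span of $\Pi$ and
$\Lambda$. This span has dimension $a+2$. Now count dimensions. \eop

\begin{lem}\label{cut}
Let $\dim\Lambda=a$, and let $\mu$ be a linear form vanishing on
$\Lambda$. For general $u\in\Lambda\otimes_kS$,
$$\kappa(\omega+u\,\mu(\omega))\le
\max\big(\dim(C(\omega)\cap Z(\mu(\omega))),\;\dim C_\Lambda(\omega)-a\big).$$
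If $\omega=\delta f$ and $\Lambda=kv$, the same bound holds for the row
$\delta(f+c\,v\,\mu(f)^2)$, with $c\in k$ general.
\end{lem}

Proof: On $Z(\mu(\omega))$ the values of the row do not change. Take a
corner at which $\mu(\omega)$ has a value $m\ne0$. It is flat for the new
row only if all the new values lie in $\kb m$. This forces it to lie in
$C_\Lambda(\omega)$, and forces $m$ to generate $L$. Then the values of
the elements $s\mu(\omega)$, $s\in S$, span $L$. So flatness imposes $a$
independent conditions on $u$.

In the second assertion, flatness means that all entries of the new tuple
lie in the span of $1$ and $\mu(f)$ in $\mathcal{O}_W$. Then $\mu(f)$
generates $\mathcal{O}_W$, and $\mu(f)^2$ is not in this span. So at most
one value of $c$ is possible. \eop

For $0\ne v\in k^n$, let $N_v(\omega)$ be the submodule generated by the
$\lambda(\omega)$ with $\lambda(v)=0$. We call $\omega+vN_v(\omega)$ the
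{\it $v$-coset} of $\omega$. The set $C_v$ is the same for all its
members.

\begin{de}{\rm Let $t\ge0$. A vector $v\ne0$ is {\bf $t$-suitable} for
$\omega$ if $\dim C_v(\omega)\le t$, and the corners with $\Pi=\kb v$ form
a set of dimension less than $t$.}
\end{de}

\begin{lem}\label{suitable}
Let $t\ge0$ and $\kappa(\omega)\le t$.

{\rm(a)} If $t\ge h-n+2$, a general $v$ is $t$-suitable. If
$t\ge h-n+3$, so is a general $v$ in any given hyperplane.

{\rm(b)} Let $v$ be $t$-suitable, and let $\mu$ be general with
$\mu(v)=0$. For any $\rho$ in the $v$-coset of $\omega$, and general
$s\in S$, we have $\kappa(\rho+vs\mu(\omega))<t$.
\end{lem}

Proof: (a) The first condition follows from Lemma \ref{direction}. For
the second, pick a point on each component of $C(\omega)$, and take $v$
outside the corresponding lines $\Pi$. This is possible inside a
hyperplane because $n\ge3$.

(b) Each $t$-dimensional component of $C_v(\omega)$ has a point with
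$\Pi\ne\kb v$. Hence $C_v(\omega)\cap Z(\mu(\omega))$ has dimension less
than $t$. As $C(\rho)\subset C_v(\rho)=C_v(\omega)$, we may apply
Lemma \ref{cut} to $\rho$. \eop

\begin{pr}\label{few}
Every $\E_n(S)$-orbit contains a row with $\kappa\le h-n+1$. Every tame
orbit contains a tuple $f$ with $\kappa(\delta f)\le h-n+1$.
\end{pr}

Proof: As long as $\kappa\ge\max(0,h-n+2)$, Lemma \ref{suitable} lowers
it. For tuples, use the second assertion of Lemma \ref{cut} in the proof
of (b). The substitution occurring there is conjugate under $\SL_n(k)$ to
a generator of $\T_n(R)$. \eop

\begin{rmk}\label{nonfinite}{\rm The proof of the second assertion of
Proposition \ref{few} uses only that $A$ is finitely generated as an
$R$-algebra.}
\end{rmk}

We now prove a version for chains of operations. Call two rows
{\it $t$-connected} if they are joined by a chain of transvections in
which every row, including the two ends, has $\kappa\le t$.

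\begin{pr}\label{chain}
Two rows with $\kappa\le h-n+2$ in the same $\E_n(S)$-orbit are
$(h-n+2)$-connected.
\end{pr}

Proof: They are $h$-connected. So it suffices to show, for
$t\ge\max(0,h-n+3)$, that $t$-connected rows with $\kappa<t$ are
$(t-1)$-connected. To each row $\omega$ with $\kappa(\omega)\le t$ we
shall attach a class $[\omega]$ of $(t-1)$-connected rows.

{\it Step $(1)$:} Let $v$ be $t$-suitable for $\omega$. By
Lemma \ref{suitable}(b), the $v$-coset of $\omega$ has members with
$\kappa<t$. Any two of them are joined by a chain of transvections inside
the coset. Add the same general $vs\mu(\omega)$ to every row of this
chain. All the resulting rows have $\kappa<t$, and the new ends are
transvections of the old ones. So these members lie in a single class
$[\omega,v]$.

{\it Step $(2)$:} This class does not depend on $v$. It is enough to
compare $v$ with a general $v'$. Put $\Lambda=kv+kv'$. Then $v'$ is
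$t$-suitable, and $\dim C_\Lambda(\omega)\le t$ by Lemma
\ref{direction}. On each $t$-dimensional component of $C(\omega)$ choose,
before choosing $v'$, a point with $\Pi\ne\kb v$. Since $n\ge3$, none of
these lines lies in $\Lambda\otimes\kb$. So for general $\mu$ vanishing
on $\Lambda$, the set $C(\omega)\cap Z(\mu(\omega))$ has dimension less
than $t$. By Lemma \ref{cut}, for general $(s,s')$ the three rows
$$\omega+vs\mu(\omega),\qquad\omega+(vs+v's')\mu(\omega),\qquad
\omega+v's'\mu(\omega)$$
have $\kappa<t$. Consecutive ones differ by a transvection. Hence
$[\omega,v]=[\omega,v']$, and we denote this class by $[\omega]$. If
$\kappa(\omega)<t$, then $\omega\in[\omega]$.

{\it Step $(3)$:} Let $\omega'=\omega+v_0s_0\lambda(\omega)$ be a
transvection with $\lambda\ne0$, and let both rows have $\kappa\le t$.
Choose $v\in\ker\lambda$ which is $t$-suitable for both. As
$\lambda(v)=0$, we have $N_v(\omega)=N_v(\omega')$. Take $\mu$ as in
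Lemma \ref{suitable}(b) for both rows, and put
$m=s\mu(\omega)+s'\mu(\omega')$. For each $s'$, a general $s$ gives
$\kappa(\omega+vm)<t$. For each $s$, a general $s'$ gives
$\kappa(\omega'+vm)<t$. These conditions are constructible, so a general
pair $(s,s')$ satisfies both. The rows $\omega+vm$ and $\omega'+vm$ still
differ by the given transvection. Thus $[\omega]=[\omega']$, which
completes the proof. \eop

\section{\large Generic Rows}

\begin{de}{\rm Let $\theta=(W,D)\in\Theta$. If $W$ is planar, only the
side $D$ is called {\it admissible}. Otherwise all sides of $W$ are
admissible. For $m\in M$ put
$$e_\theta(m)=\begin{cases}
2&\mbox{if $m$ kills a corner of $W$,}\\
1&\mbox{if it kills no corner, but kills an admissible side,}\\
0&\mbox{otherwise.}\end{cases}$$
The {\it weight} of a row is $w_\theta(\omega)=\sum_ie_\theta(\omega_i)$.
For $c\ge0$, the row is {\bf $c$-generic} if for all $w$
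$$\dim\{\theta:w_\theta(\omega)\ge w\}\le h+c-w.$$}
\end{de}

\begin{rmk}\label{isgood}{\rm If $2p>h+c$, then any $p$ entries of a
$c$-generic row generate a good submodule. Indeed, a corner killed by all
of them would give a point of weight at least $2p$.}
\end{rmk}

We regard the columns of $g\in\GL_n(k)$ as linear forms $g_1,\ldots,g_n$,
so that $\omega g=(g_1(\omega),\ldots,g_n(\omega))$.

\begin{lem}\label{basis}
{\rm(a)} If $\kappa(\omega)\le h-n+1+c$, then $\omega g$ is $c$-generic
for general $g\in\GL_n(k)$.

{\rm(b)} Let $\kappa(\omega),\kappa(\omega')\le h-n+2$, and let
$g_1,\ldots,g_{n-1}$ be general. Then any row whose $i$-th entry is
$g_i(\omega)$ or $g_i(\omega')$, for each $i<n$, is $3$-generic.
\end{lem}

Proof: (a) Fix $\theta=(W,D)$. The forms $\lambda$ for which
$\lambda(\omega)$ kills a given side form a hyperplane. For a corner they
form a subspace of codimension $2$, unless the corner is flat. So if $W$
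has no flat corner, the condition $w_\theta(\omega g)\ge w$ has
codimension at least $w$ in $\GL_n$.

A flat corner $(x,W)$ defines the same hyperplane as any side through
$x$. Two distinct points of $W$ lie on a common side, so all flat corners
of $W$ define one hyperplane. At most $n-1$ columns of $g$ lie in it. So
in this case the codimension is at least $w-(n-1)$. These $\theta$ form a
set of dimension at most $\kappa(\omega)$, and (a) follows.

(b) The last entry contributes at most $2$. If $W$ has no corner which
is flat for $\omega$ or $\omega'$, the codimension is at least $w-2$.
Otherwise it is at least $w-2-(n-1)$, and $\theta$ lies in a set of
dimension at most $h-n+2$. \eop

\begin{pr}\label{genericchain}
Let $\omega,\omega'$ be rows in the same $\E_n(S)$-orbit, both with
$\kappa\le h-n+2$. Then there are $g,g'\in\SL_n(k)$ such that $\omega g$
and $\omega'g'$ are joined by a chain of moves through $3$-generic rows.
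\end{pr}

Proof: We may allow, besides moves, multiplication by diagonal matrices
in $\SL_n(k)$. These preserve genericity and can be postponed to the end
of a chain.

For a row $\rho$ with $\kappa(\rho)\le h-n+2$, let $U(\rho)\subset\GL_n$
be the interior of the set of $g$ for which $\rho g$ is $1$-generic. It
is dense by Lemma \ref{basis}(a), and stable under scaling the columns.
We claim that the rows $\rho g$, with $g\in U(\rho)\cap\SL_n(k)$, are all
joined to one another. Given two such matrices, replace their columns, one
at a time, by those of a general matrix $\gamma$. Scale each new column
so that the determinant stays $1$. Each replacement is then a move, and
all the matrices lie in $U(\rho)$. The two final matrices differ by a
diagonal matrix. This proves the claim.

By Proposition \ref{chain} and the claim, it remains to treat one
transvection $\omega'=\omega+vs\lambda(\omega)$, with $\lambda\ne0$. Take
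a general $g\in U(\omega)\cap U(\omega')$, and scale $g_n$ so that
$\det g=1$. Rescale $\lambda$ and $s$ so that
$\det(g_1,\ldots,g_{n-1},\lambda)=1$. A move at $n$ takes $\omega g$ to
$$(g_1(\omega),\ldots,g_{n-1}(\omega),\lambda(\omega)).$$
Since $g_i(\omega')=g_i(\omega)+g_i(v)s\lambda(\omega)$, moves at
$1,\ldots,n-1$ replace each $g_i(\omega)$ by $g_i(\omega')$. As
$\lambda(\omega)=\lambda(\omega')$, a last move at $n$ leads to
$\omega'g$. All these rows are $3$-generic by Lemma \ref{basis}(b). \eop

Next we show that an entry can be made exact without loss of genericity.

\begin{lem}\label{replace}
Let $\omega$ be $c$-generic, and let $i\ne j$. Let $N$ be generated
either by all entries except $\omega_j$, or by all entries except
$\omega_i,\omega_j$. Assume that $N$ is good. Choose $f_0$ with
$\delta f_0\in\omega_j+N$, and let $V$ be the $k$-span of a finite set of
$R$-module generators of $A_N$. For general $f\in f_0+V$, the row
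obtained on replacing $\omega_j$ by $\delta f$ is $c$-generic.
\end{lem}

Proof: The element $f_0$ exists by Lemma \ref{good}. Fix
$\theta=(W,D)$. With one exception, we shall show:
\begin{equation}\label{jump}
\mbox{the condition }e_\theta(\delta f)\ge e_\theta(\omega_j)+a
\mbox{ has codimension at least $a$ in }f_0+V.
\end{equation}
On the set of $\theta$ satisfying (\ref{jump}), the required bound follows
by stratifying according to the old weight and counting dimensions.

The image of $V\otimes\kb$ in $\mathcal{O}_W$ is the image of
$A_N\otimes\kb$, hence a subalgebra $O'$. It is not $\kb$, because
$\delta A_N$ generates the good module $N$.

{\it Case $(1)$:} $O'=\mathcal{O}_W$. Then $f$ is constant on a given
side in codimension $1$, and on $W$ in codimension $2$. So (\ref{jump})
holds.

In the remaining cases $\dim O'=2$. The conductor of $O'$ is the ideal
$I_{D'}$ of a side $D'$, and $O'=\kb+I_{D'}$. This is the only side on
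which $O'$ is constant, since two distinct ideals of dimension $1$ span a
proper ideal. The module $N$ kills $D'$.

{\it Case $(2)$:} $\omega_j$ does not kill $D'$. Then $f$ is never
constant on $D'$, nor on $W$. It is constant on any other given side in
codimension $1$. So (\ref{jump}) holds.

{\it Case $(3)$:} $\omega_j$ kills $D'$. Then $f|_W$ ranges over $O'$.
It is constant in codimension $1$, and otherwise $\delta f$ kills only
the side $D'$. So (\ref{jump}) holds unless $W$ is planar, $D\ne D'$ and
$e_\theta(\omega_j)=0$. In this exceptional situation the weight rises by
$2$ in codimension $1$.

Let $w$ be the raised weight, and put $\theta'=(W,D')$. Each entry
generating $N$ kills $D'$. So it contributes either $2$ at both $\theta$
and $\theta'$, or $0$ at $\theta$ and $1$ at $\theta'$. The latter
happens at least once, as $N$ is good. Also $e_{\theta'}(\omega_j)=1$.

If $\omega_i$ is among the generators of $N$, or if
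$e_\theta(\omega_i)\ne1$, it follows that $w_{\theta'}(\omega)\ge w$.
Then $W$ varies in a set of dimension at most $h+c-w$, and $D$ adds at
most one parameter. Otherwise $w_{\theta'}(\omega)\ge w-1$, and $D$ is
determined by $W$, being the only side killed by $\omega_i$. In both
situations $\theta$ varies in a set of dimension at most $h+c-w+1$. The
condition of codimension $1$ on $f$ gives the required bound. \eop

\section{\large Equality of orbits}

\begin{thm}\label{main}
Let $k$ be an infinite field of characteristic $\ne2$, let $R$ be a
finitely generated $k$-algebra, and let $A$ be a finite commutative
$R$-algebra. Let $h$ be as in Definition \ref{triangle}, and $n\ge3$. Then
$$\delta:\Gen_n(A)/\T_n(R)\longrightarrow\Gen_n(M)/\E_n(S)$$
is surjective if $2n\ge h+3$, and bijective if $2n\ge h+8$.
\end{thm}

Proof: Let $2n\ge h+3$. By Proposition \ref{few} and Lemma
\ref{basis}(a), every $\E_n(S)$-orbit contains a $0$-generic row. (Scale a
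column of $g$ to make its determinant $1$.) By Remark \ref{isgood}, any
$n-1$ entries of such a row generate a good submodule. Apply Lemma
\ref{replace} for $j=1,\ldots,n$ in turn. Each step is a move and keeps
the row $0$-generic. We end with a row $\delta f$, and $f\in\Gen_n(A)$ by
Lemma \ref{basic}. This proves surjectivity.

Now let $2n\ge h+8$, and let $\delta f$ and $\delta f'$ be in the same
$\E_n(S)$-orbit. Let $\mathcal{G}_m$ be the set of $3$-generic rows whose
first $m$ entries are exact. By Remark \ref{isgood}, any $n-2$ entries of
a row in $\mathcal{G}_m$ generate a good submodule. By Propositions
\ref{few} and \ref{genericchain}, after changing $f$ and $f'$ within their
tame orbits, $\delta f$ and $\delta f'$ are joined by moves in
$\mathcal{G}_0$. We show by induction that they are joined by moves in
$\mathcal{G}_m$, for all $m\le n$.

Take a chain in $\mathcal{G}_m$, and put $j=m+1$. Consider a step
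$\rho\to\rho'$ which is a move at $i\ne j$. The entries other than the
$i$-th and $j$-th are common to $\rho$ and $\rho'$, and generate a good
submodule $N$. By Lemma \ref{replace} there is an exact element of
$\rho_j+N$ whose substitution for the $j$-th entry leaves both rows
$3$-generic. The new rows $\rho^*,\rho'^*$ lie in $\mathcal{G}_{m+1}$.
They still differ by a move at $i$, since the submodule generated by the
entries other than the $i$-th is unchanged.

Replace each such step by $\rho\to\rho^*\to\rho'^*\to\rho'$. The outer
arrows are moves at $j$. Now combine each run of consecutive moves at $j$
into a single move. The only rows left are $\delta f$, $\delta f'$ and
the starred ones. So we have a chain in $\mathcal{G}_{m+1}$.

A chain in $\mathcal{G}_n$ lifts to a chain of tuples starting at $f$, in
which one entry changes at each step. The last tuple differs from $f'$ by
elements of $\ker\delta$. So we may prolong the chain to $f'$, one entry at
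a time, without changing the row. At each step the change in the entry
lies in $A_N$, where $N$ is the good submodule generated by $\delta$ of
the other entries. By Lemma \ref{poly} it is a polynomial over $R$ in
those entries. Hence $f$ and $f'$ are in the same tame orbit. \eop

\begin{rmk}\label{sharp}{\rm Surjectivity can fail when $2n=h+2$. Let
$k=\mathbb{R}$, let $R$ be the coordinate ring of
$S^{n-1}\times S^{n-1}$, and let $A=R^3$. Then $h=2n-2$, and an element of
$\Gen_n(M)$ is a triple $(v_{12},v_{23},v_{13})$ of unimodular rows over
$R$. Each $v_{ij}$ maps the real points to $\mathbb{R}^n\setminus0$. It
thus defines a class $\alpha_{ij}$ in $H^{n-1}(-,\mathbb{Z}/2)$, which
depends only on its elementary orbit.

A tuple in $\Gen_n(A)$ gives a map to the space $F_3(\mathbb{R}^n)$ of
three distinct points. By Arnold's relation in the cohomology of this
space (see \cite{co}), its classes satisfy
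$$\alpha_{12}\alpha_{23}+\alpha_{23}\alpha_{13}+\alpha_{13}\alpha_{12}=0.$$
This fails if $v_{12},v_{23}$ are the coordinate rows of the two spheres
and $v_{13}=e_1$.}
\end{rmk}

\section{\large Decrease in the number of generators}

We first apply the theorem to embeddings of varieties. The inequality in
the following criterion is the one in Haefliger's existence theorem.

\begin{thm}\label{embed}
Let $X=\Spec A$ be a smooth affine variety of dimension $d\ge2$ over $k$,
and let $2N\ge3d+3$. The following are equivalent.

{\rm(a)} $X$ has a closed embedding in $\mathbb{A}^N$.

{\rm(b)} There is a Noether normalisation $R=k[x_1,\ldots,x_d]\subset A$
with $h\le d$, for which the module $M$ is generated by $N-d$ elements.
\end{thm}

Proof: If (b) holds, Theorem \ref{main} with $n=N-d$ gives $N-d$
generators of $A$ over $R$. This proves (a).

Conversely, let $f$ be an embedding in $\mathbb{A}^N$. For $A$ as a
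$k$-algebra, the variety $\Theta$ has dimension $3d$. Indeed, the
subschemes of length $3$ of $X$ depend on $3d$ parameters, and the planar
ones on $3d-4$. By Remark \ref{nonfinite} we may assume that
$\kappa(\delta f)\le3d-N+1\le2d$. A general linear projection of $f(X)$
to $\mathbb{A}^d$ is finite. For it to be constant on $W$ is a condition
of codimension $2d$ if $f(W)$ spans a plane, and of codimension $d$ if
$f(W)$ lies on a line. The latter $W$ form a set of dimension
$\kappa(\delta f)$. So a general projection has $h\le d$. The remaining
$N-d$ coordinates generate $A$ over $R$, and (b) follows from Lemma
\ref{basic}. \eop

If $A$ is \'etale over $R$, each fibre contains finitely many triangles,
none of them planar. So $h\le\dim R$.

\begin{thm}\label{galois}
Let $\dim R=d\ge2$, and let $A$ be a Galois $R$-algebra whose group $G$
has odd order.

{\rm(a)} $A$ is generated over $R$ by $\lceil(d+3)/2\rceil$ elements.

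{\rm(b)} Let $G'$ contain one element of each pair $\{g,g^{-1}\}$,
$g\ne1$. If $2n\ge d+8$, then $f\mapsto(f-gf)_{g\in G'}$ induces a
bijection
$$\Gen_n(A)/\T_n(R)\;\cong\;\prod_{g\in G'}\Um_n(A)/\E_n(A).$$

{\rm(c)} For $k=\mathbb{R}$ and $d$ odd, the bound in {\rm(a)} is
attained.
\end{thm}

Proof: The map $a\otimes b\mapsto(a\cdot gb)_g$ identifies $B$ with
$\prod_{g\in G}A$. The involution $\tau$ is trivial on the factor $g=1$.
For $g\ne1$ it exchanges the factors $g$ and $g^{-1}$, which are distinct.
Hence $S\cong A\times\prod_{G'}A$ and $M\cong\prod_{G'}A$. In particular
$M$ is cyclic. So (a) and (b) follow from Theorem \ref{main}.

For (c), let $A$ be the real coordinate ring of the unit sphere
$S^d\subset\mathbb{C}^{(d+1)/2}$. Let $G=\mathbb{Z}/3$ act by cube roots
of unity. The action on $\Spec A$ is free, so $A$ is Galois over
$R=A^G$. A generating $n$-tuple $f$ gives an equivariant map
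$$S^d\to F_3(\mathbb{R}^n),\qquad x\mapsto(f(x),f(gx),f(g^2x)).$$
The manifold $F_3(\mathbb{R}^n)$ has no cohomology above degree $2n-2$
\cite{co}, and $G$ acts freely on it. By Smith theory its quotient has no
cohomology mod $3$ above this degree. But the composite
$S^d/G\to F_3(\mathbb{R}^n)/G\to BG$ is non-zero on
$H^d(-,\mathbb{Z}/3)$. So $d\le2n-2$. As $d$ is odd, $2n\ge d+3$. \eop

For a general \'etale algebra we have $B=A\times B'$, and $\tau$ acts
freely on $\Spec B'$. The quotient $Y$ is the scheme of unordered pairs
of distinct points in the fibres. It is finite \'etale over $\Spec R$,
and $M$ is a line bundle on $Y$ whose square is trivial. An element of
$\Gen_n(M)$ is a unimodular element of the projective module $M^n$. So the
splitting theorems for projective modules apply. We recall two of them.

\begin{thm}\label{split}
Let $Y$ be a smooth affine variety of dimension $d\ge3$ over an
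algebraically closed field $k$.

{\rm(a) (\cite{mu})} The group ${\rm CH}^d(Y)$ is torsion free. A
projective module of rank $d$ has a unimodular element if and only if its
top Chern class vanishes.

{\rm(b) (\cite{abh})} If $k$ has characteristic $0$, a projective module
of rank $d-1$ has a unimodular element if and only if its top Chern class
vanishes.
\end{thm}

\begin{cor}
Let $R$ be a smooth affine domain of dimension $d$ over an algebraically
closed field $k$ of characteristic $\ne2$. Let $A$ be a finite \'etale
$R$-algebra of any degree.

{\rm(a)} If $d\ge3$, then $A$ is generated over $R$ by $d$ elements.

{\rm(b)} If $d\ge5$ and $k$ has characteristic $0$, then $A$ is generated
by $d-1$ elements if and only if $c_1(M)^{d-1}=0$ in ${\rm CH}^{d-1}(Y)$.
\end{cor}

Proof: In both cases the number $n$ of generators in question satisfies
$2n\ge d+3$. By Theorem \ref{main}, $A$ has $n$ generators if and only if
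$M^n$ has a unimodular element. The top Chern class of $M^n$ is
$c_1(M)^n$, which is killed by $2$. Now apply Theorem \ref{split} to each
component of $Y$. \eop

\begin{thebibliography}{99}

\bibitem{abh} A. Asok, T. Bachmann, M. J. Hopkins, On
$\mathbb{P}^1$-stabilization in unstable motivic homotopy theory,
arXiv:2306.04631.

\bibitem{bms} S. Bloch, M. P. Murthy, L. Szpiro, Zero cycles and the
number of generators of an ideal, M\'em. Soc. Math. France 38 (1989),
51--74.

\bibitem{cr} P. Chattopadhyay, R. A. Rao, Equality of linear and
symplectic orbits, arXiv:1108.1288.

\bibitem{co} F. R. Cohen, The homology of $\mathcal{C}_{n+1}$-spaces,
$n\ge0$, in: The homology of iterated loop spaces, Lecture Notes in
Math. 533, Springer, 1976.

\bibitem{eg} Y. Eliashberg, M. Gromov, Embeddings of Stein manifolds of
dimension $n$ into the affine space of dimension $3n/2+1$, Ann. of Math.
136 (1992), 123--135.

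\bibitem{fr} U. A. First, Z. Reichstein, On the number of generators of
an algebra, C. R. Math. Acad. Sci. Paris 355 (2017), 5--9.

\bibitem{ge} M. Gromov, Y. Eliashberg, Removal of singularities of smooth
mappings, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 600--626.

\bibitem{gu} A. Gupta, Optimal injective stability for the symplectic
$K_1{\rm Sp}$ group, arXiv:1511.09419.

\bibitem{ha} A. Haefliger, Plongements diff\'erentiables dans le domaine
stable, Comment. Math. Helv. 37 (1962/63), 155--176.

\bibitem{ka} S. Kaliman, Extensions of isomorphisms between affine
algebraic subvarieties of $k^n$ to automorphisms of $k^n$, Proc. Amer.
Math. Soc. 113 (1991), 325--334.

\bibitem{mu} M. P. Murthy, Zero cycles and projective modules, Ann. of
Math. 140 (1994), 405--434.

\bibitem{sw} A. K. Shukla, B. Williams, Classifying spaces for \'etale
algebras with generators, Canad. J. Math. 73 (2021), 854--874.

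\bibitem{sr} V. Srinivas, On the embedding dimension of an affine
variety, Math. Ann. 289 (1991), 125--132.

\end{thebibliography}
\end{document}
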